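\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,slashed}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\epsilon}
\newcommand{\scri}{\mathscr I}
\newcommand{\slg}{\slashed g}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\bH}{\mathbf H}
\newcommand{\CI}{\mathcal C^\infty}
\newcommand{\pfstep}[1]{\smallskip$\bullet$\ \underline{\textit{#1}}}

\begin{document}

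\title[Ultrarelativistic collisions]{Trapped surfaces in ultrarelativistic collisions of gravitational waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two smooth gravitational wave packets in $(3+1)$-dimensional vacuum, however weak, create a closed trapped surface when they arrive from past null infinity and collide at sufficiently high energy. If each packet vanishes near the direction from which the other one arrives, this holds whenever the Penrose--Eardley--Giddings criterion for colliding shock waves is strictly satisfied, and the surface has the area predicted by that criterion. For head-on collisions which occur before the packets focus, the profiles are arbitrary. Consequently, the stability of Minkowski space cannot be formulated in terms of any Lorentz invariant norm of the incoming radiation.
\end{abstract}

\maketitle

\section{Introduction}
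\label{SI}

Relative motion alone can cause gravitational collapse. We show that two solutions of the Einstein vacuum equations, each as close to Minkowski space as one likes, produce a trapped surface when they collide fast enough.

We use units with $G=c=1$. On $\R_t\times\R^2_y\times\R_z$, put
\[
  u=t-z,\quad v=t+z,\quad r=|(y,z)|,\quad \omega=(y,z)/r,\quad w=t+r,
\]
so that the Minkowski metric is $\eta=-\dd u\,\dd v+\dd y^2$. A \emph{radiation field} is a smooth family $\psi(w,\cdot)$ of trace-free symmetric 2-tensors on $(\Sph^2,\slg)$ with compact support in $w$. We regard it as a spacetime tensor using $T_\omega\Sph^2\subset\R^3$. It prescribes the leading term $r^{-1}\psi$ of $g-\eta$ at past null infinity $\scri^-$; see Definition~\ref{DefRad}. Its energy per solid angle, and the component of its momentum that will matter, are
\[
  \cE(\omega)=\frac1{32\pi}\int|\pa_w\psi|^2\,\dd w,\qquad \mu=\frac12\int_{\Sph^2}(1-\omega_3)\,\cE\,\dd\omega.
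\]
If $\psi\neq0$, then $\mu>0$. Given two radiation fields $\psi_\pm$, two points $y_\pm\in\R^2$, and $\gamma>1$, we put the packets on a collision course using the Poincar\'e transformations
\begin{equation}
\label{EqBoost}
  B_+(u,v,y)=(u/\gamma,\ \gamma v,\ y+\gamma y_+),\qquad B_-(u,v,y)=(\gamma v,\ u/\gamma,\ y+\gamma y_-).
\end{equation}
The transformed packets move in the directions $\pm\pa_z$ with energies $\gamma\mu_\pm+\cO(\gamma^{-1})$. The impact parameter and the leading order center of mass energy are
\[
  b=\gamma|y_+-y_-|,\qquad M=2\gamma\sqrt{\mu_+\mu_-}.
\]

\begin{thm}[Main theorem, rough version]
\label{ThmI}
Let $\psi_+,\psi_-$ be nonzero radiation fields. Assume one of the following:
\begin{enumerate}
\item[(A)] $\psi_+$ and $\psi_-$ vanish for $\omega$ near the north pole $(0,0,1)$, and $b<\frac65M$;
\item[(B)] $\psi_+$ and $\psi_-$ are supported in $w>0$, and $y_+=y_-=0$.
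\end{enumerate}
Then for all large $\gamma$, there is a Ricci-flat metric $g$ near $\scri^-$ with radiation field $(B_+)_*\psi_++(B_-)_*\psi_-$ with the following properties. For large $W$, and then all large $T$, consider the data induced by $g$ on the ball $\Sigma=\{t=-T,\ w<W\}$.
\begin{enumerate}
\item $\Sigma$ contains no closed trapped surface.
\item The maximal future development of $\Sigma$ contains a trapped 2-sphere.
\item The data extend to smooth vacuum data on $\R^3$ which are Schwarzschild outside a compact set. Their maximal development is future null geodesically incomplete.
\end{enumerate}
\end{thm}

Theorem~\ref{ThmMain} gives a wider range of impact parameters and computes the area of the trapped sphere. In case (A) with $b=0$, the area can be made to approach $8\pi M^2$.

There is no upper or lower bound on the size of $\psi_\pm$. In case (A), the timing is also arbitrary: the packets may have focused, dispersed or collapsed long before they meet. In case (B), they meet before they focus. Every pair of nonzero radiation fields satisfies the support condition in (B) after a time translation.

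\begin{cor}[No Lorentz invariant stability theorem]
\label{CorI}
Let $\|\cdot\|$ be any Lorentz invariant seminorm on the space of radiation fields. Then there are radiation fields of arbitrarily small seminorm which give rise to solutions with properties \textup{(1)--(3)}.
\end{cor}

Indeed, apply case (B) to $\eps\psi_\pm$ and use the triangle inequality. An example is $\iint|\pa_w^2\psi|\,\dd w\,\dd\omega$, which is invariant under the Poincar\'e group and under scaling. It is the counterpart of the bounded variation norm in which Christodoulou \cite{ChrBV} proved small data global existence for spherically symmetric scalar fields.

Minkowski space is stable under perturbations which are small in a fixed frame \cite{CK,LR}; see \cite{Shen} for the case of borderline decay, and \cite{Hintz} for the exterior region. Small packets fall under these results (Remark~\ref{RmkSmall}). On the other side, Christodoulou \cite{ChrBH} proved that a strong short pulse forms a trapped surface. His theorem was extended to nontrivial backgrounds \cite{LukRod}, to anisotropic pulses \cite{KLR}, to the scale-critical regime \cite{AnLuk,An}, and to Cauchy data \cite{LiYu,ShenWan,ChenKl}; see \cite{Carruth} for an approach by rescaling. In this line of work, the radiation is strong on its own, and its angular profile stays under control as its strength grows. Here, each packet can be weak, and its energy concentrates at the angular scale $\gamma^{-1}$.

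That any two objects should form a black hole at high enough energy is a long-standing expectation \cite{tHooft,CP}. Its main support is Penrose's construction, described in \cite{DP}, of a marginally trapped surface for two colliding Aichelburg--Sexl shock waves \cite{AS}. Eardley--Giddings \cite{EG} extended it to nonzero impact parameters. These metrics are distributional and have point sources. Extended null sources and finite widths were studied in \cite{KV,GR}, almost plane waves in \cite{Yurtsever}, and smooth solutions numerically in \cite{CP,PE}. To our knowledge, Theorem~\ref{ThmI} is the first proof for smooth, asymptotically flat vacuum solutions.

We do not describe the spacetime after the collision. In particular, we prove neither the completeness of future null infinity nor the existence of an event horizon. Our threshold for $\gamma$ is not expected to be optimal. We also do not treat packets which fill the whole sphere of directions and meet after focusing.

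\subsection{The trapped surface}

The limiting shape is that of \cite{EG}. It consists of two sheets over a planar domain, joined along a corner, with one sheet given by $v\approx8\mu\log|y|+\text{const}$ and the other by the mirror image. The difficulty is that the limit $\gamma\to\infty$ is singular on the axis, exactly where each sheet has to pass behind a packet.

The logarithm resolves this. In case (A), the sheet reaches the axis at $v\approx-8\mu\log\gamma$ in the frame of the packet. At that time, the packet is still far from its focus, and thus it is weak regardless of its profile. We only need to cross a slab of bounded thickness near $\scri^-$, where the Raychaudhuri equation converts energy into negative expansion. The rest of the surface can be kept in a region which is exactly flat. Since the two packets are causally disjoint in the past of the surface, their sum is an exact solution there, as for colliding plane waves \cite{KP}. In case (B), the sheets lie on light cones; the idea of using non-round sections of a cone is taken from \cite{KLR}.

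\subsection{Edge metrics at past null infinity}

We need solutions near $\scri^-$ with prescribed radiation and precise support properties. Existence results near $\scri^-$ are known \cite{Kannar,ChrBH}. We give a direct proof, using the observation of Hintz \cite{Hintz} that near null infinity the metric is a weighted edge metric in the sense of Mazzeo \cite{Mazzeo}, with boundary defining function $r^{-1/2}$. The formal solution uses the algebra of Choquet-Bruhat's high frequency expansions \cite{CB}. Since the remaining error vanishes to infinite order, a crude edge energy estimate removes it, and the gauge modifications of \cite{Hintz} are not needed.

\subsection{Structure of the paper}

Trapped surfaces with corners in flat space are discussed in \S\ref{SM}. In \S\ref{SR}, we construct a single packet and compute how it focuses light. The theorem is proved in \S\ref{SC}.

\section{Calculations on Minkowski space}
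\label{SM}

For a spacelike surface $X(\cdot)$ with induced metric $q$, let $\bH=q^{AB}(\nabla_A\pa_BX)^\perp$ be the mean curvature vector. The expansion along a future null normal $L$ is $-g(\bH,L)$. Thus the surface is trapped if and only if $\bH$ is past timelike. Note that the normal projection of a past timelike vector is past timelike.

We parameterize the cone $w=0$ by the multiples of
\[
  X_0(\xi):\ (u,v,y)=(-|\xi|^2,-1,\xi),\qquad \xi\in\R^2.
\]
At $X_0(\xi)$, we have $r=\frac12(1+|\xi|^2)$ and $\omega=\omega(\xi):=(2\xi,|\xi|^2-1)/(1+|\xi|^2)$. The north pole corresponds to $\xi=\infty$, and
\begin{equation}
\label{EqPlane}
  t+\omega(\xi)\cdot(y,z)=\frac{u+2\xi\cdot y+|\xi|^2v}{1+|\xi|^2}.
\end{equation}

\begin{lemma}[Graphs and sections of cones]
\label{LemmaFlat}
\begin{enumerate}
\item The graph $u=U(y)$, $v=V(y)$ has $q=\dd y^2-\dd U\,\dd V$ and
\[
  \bH=\bigl((q^{AB}\pa_A\pa_BU)\,\pa_u+(q^{AB}\pa_A\pa_BV)\,\pa_v\bigr)^\perp.
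\]
If it is spacelike, then it is trapped wherever both coefficients are negative.
\item The section $p+\lambda(\xi)X_0(\xi)$, $\lambda>0$, of the past light cone of $p$ has $q=\lambda^2\,\dd\xi^2$. It is trapped wherever $\Delta\log\lambda>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is immediate. In part (2), the second fundamental form along the future directed generator is pure trace, with negative trace. The Gauss equation therefore gives $\eta(\bH,\bH)=4K=-4\lambda^{-2}\Delta\log\lambda$. If this is negative, then both expansions have the same sign.
\end{proof}

Corners of the right sign can be rounded off; compare \cite{KH} for outer trapped surfaces.

\begin{lemma}[Rounding a corner]
\label{LemmaCorner}
Let $S_\pm$ be compact surfaces which are spacelike and trapped up to the boundary. Suppose they meet only along their common boundary $c$, near which the metric is $\eta$. Let $\nu_\pm$ be the unit conormals of $c$ pointing into $S_\pm$. If $\nu_++\nu_-$ is past timelike, then an arbitrarily small change of $S_+\cup S_-$ near $c$ gives a smooth closed trapped surface, with an arbitrarily small change of area.
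\end{lemma}
\begin{proof}
Parameterize $S_+\cup S_-$ near $c$ by a continuous map $X(s,\vartheta)$ which is smooth for $\pm s\geq0$ and has $\pa_sX(\pm0,\cdot)=\pm\nu_\pm$. Let $\varphi$ be a mollifier which is positive precisely on $(-1,1)$. Let $X_\eps$ be the convolution of $X$ in $s$ with $\eps^{-1}\varphi(s/\eps)$, and put $a=\int_{-1}^{s/\eps}\varphi$.

For $|s|\leq\eps$, each derivative of $X_\eps$ of order $\leq2$ equals, up to $\cO(\eps)$, the convex combination of the two one-sided limits with weights $a$ and $1-a$. The only exception is $\pa_s^2X_\eps$, which contains the further term $\eps^{-1}\varphi(s/\eps)(\nu_++\nu_-)$. Since $\eta(\nu_+,\nu_-)<-1$, the vector $a\nu_+-(1-a)\nu_-$ has length $\geq1$ and a positive product with $\nu_+-\nu_-$. It is also orthogonal to $c$. Hence $X_\eps$ is a spacelike embedding near $c$.

Its mean curvature vector is the sum of a bounded vector and of $\eps^{-1}\varphi(s/\eps)$ times a uniformly past timelike vector. If $a$ is close to $1$ or $0$, then the bounded vector is close to the mean curvature vector of $S_+$ or $S_-$, and is thus past timelike. For all other $a$, the factor $\varphi(s/\eps)$ has a positive lower bound, and the second term dominates for small $\eps$. Finally, $X_\eps-X=\cO(\eps)$ in $\mathcal C^2$ for $|s|\geq\eps$, so we may interpolate back to $X$ at a fixed small distance from $c$.
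\end{proof}

\section{Solutions near past null infinity}
\label{SR}

\subsection{Edge frame; radiation fields}

In the coordinates $(w,r,\omega)$, we have $\eta=-\dd w^2+2\,\dd w\,\dd r+r^2\slg$. Put $x=r^{-1/2}$, so that $\scri^-=\{x=0\}$. The symbol $\cO(x^k)$ denotes $x^k$ times a function of $(w,x,\omega)$ which is smooth down to $x=0$. By a neighborhood of $\scri^-$, we mean a set which contains $\{w<W,\ t<-T_W\}$ for every $W$ and some $T_W$.

With $A=2,3$ labeling coordinates on $\Sph^2$, the \emph{edge frame} and the \emph{edge components} of a symmetric 2-tensor $h$ are
\[
  e_0=\pa_w,\quad e_1=r\pa_r,\quad e_A=x\pa_A;\qquad \bar h_{\mu\nu}=r^{-1}h(e_\mu,e_\nu).
\]
Thus $\bar\eta_{01}=1$, $\bar\eta_{AB}=\slg_{AB}$, and $\bar\eta_{00}=-x^2$.

\begin{definition}[Radiation field of a metric]
\label{DefRad}
A metric $g$ near $\scri^-$ \emph{has radiation field} $\psi$ if $g=\eta$ for $w\ll0$ and $g=\eta+r^{-1}H+h$, where:
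\begin{enumerate}
\item the Cartesian components of $H$ are compactly supported smooth functions of $(w,\omega)$, with $H(\pa_r,\cdot)=0$ and $H|_{T\Sph^2}=\psi$;
\item both the Cartesian and the edge components of $h$ are $\cO(x^3)$.
\end{enumerate}
\end{definition}

A Poincar\'e transformation $B$ has the form
\[
  (w,r,\omega)\mapsto\bigl(\kappa(\omega)w+\alpha(\omega)+\cO(x^2),\ r\kappa(\omega)^{-1}(1+\cO(x^2)),\ \omega'(\omega)+\cO(x^2)\bigr),
\]
where $\omega'$ is conformal with factor $\kappa$. It thus acts on the edge frame by a matrix which is block diagonal modulo $\cO(x)$, and it preserves this class of metrics. This defines $B_*\psi$; one has $|B_*\psi|=\kappa^{-1}|\psi|$ at corresponding points.

For $\varpi\in\CI(\Sph^2)$ and large $T$, set
\begin{equation}
\label{EqOmega}
  \Omega_\varpi=\{t<-T,\ w+|t|^{-1/4}<\varpi(\omega)\}.
\end{equation}
On bounded $w$-intervals, the differential of $w+|t|^{-1/4}-\varpi$ has squared length $-\frac12r^{-5/4}+\cO(r^{-3/2})$ for any metric as in Definition~\ref{DefRad}. Moreover, $t$ is a time function for large $T$. Hence $\Omega_\varpi$ is a past set: past directed causal curves cannot leave it.

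\subsection{Existence}

\begin{prop}[Solving from $\scri^-$]
\label{PropEx}
Let $g_1$ have radiation field $\psi$. Then there is a Ricci-flat metric $g$ near $\scri^-$ so that $g-g_1=\cO(x^3)$ in both frames. Moreover:
\begin{enumerate}
\item Suppose $g_1=\eta+r^{-1}\psi$, where $\psi$ is supported in $\{w\geq w_0,\ \omega\in K\}$ with $K$ compact. Then $g=\eta$ on
\begin{equation}
\label{EqF}
  \cF=\{t+\omega'\cdot(y,z)<w_0\ \text{for all}\ \omega'\in K\}.
\end{equation}
\item Suppose $g_1$ is Ricci-flat near $\scri^-$ for $w<\varpi(\omega)+c$, where $c>0$. Then $g=g_1$ on $\Omega_\varpi$ for large $T$.
\end{enumerate}
\end{prop}
\begin{proof}
\pfstep{The leading order operator.} Write $P(g)_{\mu\nu}=\Ric(g)(e_\mu,e_\nu)$. The commutators of the $e_\mu$, and $r^{-1}e_\mu r$, have coefficients which are smooth down to $x=0$. So $P(g)$ is a smooth function of $(w,x,\omega)$, of $\bar g$, and of the derivatives of $\bar g$ of order $\leq2$ along the $e_\mu$.

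Each $e_A$ gains a factor of $x$. Therefore, adding a tensor $h$ with edge components $\cO(x^k)$, $k\geq1$, changes $P(g)$, modulo $\cO(x^{k+1})$, by the linearized Ricci tensor of the flat metric $2\,\dd w\,\dd r+r^2\slg_{AB}\,\dd\omega^A\dd\omega^B$. Here $\slg_{AB}$ is frozen, and angular derivatives are dropped. Take
\begin{equation}
\label{EqAnsatz}
  \bar h_{0\mu}=0,\quad \bar h_{11}=x^ka,\quad \bar h_{1A}=x^kb_A,\quad \bar h_{AB}=x^k(\hat c_{AB}+c\,\slg_{AB}),
\end{equation}
where $\hat c$ is trace-free and $a,b,c,\hat c$ depend on $(w,\omega)$. Since $\pa_w$ is parallel for the flat model, the usual formula for the linearized Ricci tensor shows that the $x^k$-coefficient $S$ of $P(g)$ changes by
\begin{equation}
\label{EqLin}
\begin{aligned}
  \delta S_{00}&=-\pa_w^2c, &\qquad \delta S_{0A}&=\tfrac12\pa_w^2b_A,\\
  \delta S_{01}&=\tfrac12\pa_w^2a-(1-\tfrac k2)\pa_wc, & \delta\hat S_{AB}&=-(1-\tfrac k2)\pa_w\hat c_{AB}.
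\end{aligned}
\end{equation}

Suppose next that $P(g)=x^kS+\cO(x^{k+1})$, and that the six components $S_{0\mu}$, $\hat S_{AB}$ vanish. Write $S_{AB}=s\slg_{AB}$. The leading order part of the contracted Bianchi identity reads
\begin{equation}
\label{EqBianchi}
  \pa_ws=0,\qquad \pa_wS_{1A}=0,\qquad \pa_wS_{11}=(1-\tfrac k2)s.
\end{equation}
As $S=0$ for $w\ll0$, this forces $S=0$.

\pfstep{Formal solution.} The edge components of $g_1-\eta$ are $x^2\psi+\cO(x^3)$. Equations \eqref{EqLin} and \eqref{EqBianchi} with $k=2$ give $P(g_1)=\cO(x^3)$. For $k\geq3$, we integrate \eqref{EqLin} from $w=-\infty$ to remove the six components at order $x^k$; the other four then vanish by \eqref{EqBianchi}. Borel's lemma produces a metric $g_a$ with $P(g_a)=\cO(x^\infty)$. Tensors of the form \eqref{EqAnsatz} have Cartesian components $\cO(x^k)$, so $g_a-g_1=\cO(x^3)$ in both frames.

Only differentiations and forward integrations in $w$ were used. Thus $g_a=\eta$ on $\cF$ in case (1), and $g_a=g_1$ for $w<\varpi+c$ in case (2).

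\pfstep{Exact solution.} We solve
\[
  \Ric(g)-\delta_g^*\Upsilon=0,\qquad \Upsilon_\mu=g_{\mu\nu}g^{\kappa\lambda}\bigl(\Gamma(g)^\nu_{\kappa\lambda}-\Gamma(g_a)^\nu_{\kappa\lambda}\bigr),
\]
where $\delta_g^*$ is the symmetric gradient. For $h=g-g_a$, this is a quasilinear wave system
\[
  \bar g^{\mu\nu}e_\mu e_\nu\bar h=F(\bar h,e\bar h)+\cO(x^\infty),\qquad F(0,0)=0,
\]
with coefficients smooth down to $x=0$.

Fix $W$, and work in $w+|t|^{-1/4}<W$. All solutions will vanish for $w\ll0$, so $w$ ranges over a bounded interval. The Riemannian metric $\dd w^2+r^{-2}\dd r^2+r\slg$, which makes the edge frame uniformly bounded, has bounded geometry, and $\tau=w-\log r$ is a uniform time function. The boundary $w+|t|^{-1/4}=W$ is spacelike, and contributes to energy estimates with a good sign, as long as $|\bar h|\leq Cx$.

Solve with zero data at $\tau=\tau_1$. Let $E_m(\tau)$ be the $H^m$ norm of $(\bar h,e\bar h)$ on a level set of $\tau$. As long as $E_5\leq e^\tau$, the standard energy estimate gives, in integrated form,
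\[
  \frac{\dd}{\dd\tau}E_m\leq C_mE_m+C_{m,N}e^{N\tau}\qquad\text{for all}\ m\geq5\ \text{and all}\ N,
\]
with constants independent of $\tau_1$. Taking $N>C_m+1$ yields $E_m\leq C'_{m,N}e^{N\tau}$. This closes the bootstrap for $\tau\leq\tau_0$, with $\tau_0$ independent of $\tau_1$. Letting $\tau_1\to-\infty$ along a subsequence gives a solution $h=\cO(x^\infty)$.

The same estimate shows that rapidly decaying solutions are unique, so the solutions for different $W$ fit together. By the Bianchi identity, $\Upsilon$ solves a homogeneous linear wave equation. Since it decays rapidly, it vanishes, and so $\Ric(g)=0$. Finally, by finite speed of propagation, $h$ vanishes on every past set on which $g_a$ is Ricci-flat. This gives (1) and (2).
\end{proof}

\subsection{Crossing a packet}

Let $g=\eta+r^{-1}\psi+\cO(x^3)$ be as in Proposition~\ref{PropEx}(1). Define $\sigma\geq0$ on $\R^2_\xi$ by
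\begin{equation}
\label{EqSigma}
  \sigma\,\dd\xi=4\pi(1-\omega_3)\,\cE\,\dd\omega,\qquad\text{so that}\quad \int\sigma\,\dd\xi=8\pi\mu.
\end{equation}

\begin{lemma}[Focusing]
\label{LemmaPush}
Fix $R>0$, a function $\zeta\in\CI_{\rm c}(\{|\xi|<R\};[0,1])$, and a bounded set $\mathcal Y\subset\CI(\{|\xi|\leq R\};\R^4)$. There are constants $s_0,W,C$ so that the following holds for all large $\Lambda$.

Suppose the surface $S=\{\Lambda X_0(\xi)+Y(\xi)\}$, $Y\in\mathcal Y$, lies in $w<w_0$. Let $L$ be its null normal close to $\pa_u$, normalized by $\dd u(L)=1$, and let $\theta$ be its expansion. Then $S'=\exp(s_0\zeta L)$ is a spacelike surface in $|w|<W$. Its expansion $\theta'$ along $L$ satisfies
\[
  \theta'\leq\theta\ \text{everywhere},\qquad \theta'\leq\theta-\Lambda^{-2}\sigma+C\Lambda^{-5/2}\ \text{where}\ \zeta=1,
\]
and its other future null expansion is negative.
\end{lemma}
\begin{proof}
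In this proof, $\cO(\cdot)$ refers to Cartesian components and includes derivatives in $\xi$ and in the affine parameter $s$.

At points $\Lambda X_0(\xi)+Y'$ with $Y'$ bounded, the functions $w$, $\omega$, $r/\Lambda$ depend smoothly on $(\xi,Y')$, uniformly in $\Lambda$. The Christoffel symbols there are $\cO(\Lambda^{-1})$. The tangent vectors of $S$ are
\[
  E_A=\Lambda^{-1}\pa_{\xi^A}X=\pa_{y^A}-2\xi_A\pa_u+\cO(\Lambda^{-1}).
\]
They are orthonormal, orthogonal to $\pa_u$, and annihilated by $\dd w$, all up to $\cO(\Lambda^{-1})$. Hence $L=\pa_u+\cO(\Lambda^{-1})$, and the geodesics with initial velocity $L$ satisfy
\[
  X(s,\xi)=X(0,\xi)+s\pa_u+\cO(\Lambda^{-1})
\]
for bounded $s$. Since $\dd w(\pa_u)=\frac12(1-\omega_3)$ has a positive lower bound, we can fix $s_0$ so that they have left the support of $\psi$ at $s=s_0$. This also determines $W$.

These geodesics rule a null hypersurface. Along them, $\pa_sE_A=\cO(\Lambda^{-2})$, so its second fundamental form is
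\[
  \chi_{AB}=\tfrac12\pa_s\,g(E_A,E_B)=\frac{1-\omega_3}{4r}\,\pa_w\psi(E_A,E_B)+\cO(\Lambda^{-3/2}).
\]
An orthonormal frame tangent to a cone $w={\rm const}$ projects to an orthonormal frame on $\Sph^2$. Thus, up to $\cO(\Lambda^{-1})$, the matrix $\psi(E_A,E_B)$ is trace-free and has norm $|\psi|$. Using $r^2\,\dd\omega=\Lambda^2\,\dd\xi$ to leading order, we get
\[
  \int_0^{s_0}|\chi|^2\,\dd s=\frac{4\pi(1-\omega_3)\,\cE}{r^2}+\cO(\Lambda^{-5/2})=\Lambda^{-2}\sigma+\cO(\Lambda^{-5/2}).
\]
The expansion along $L$ of a section of a null hypersurface does not depend on the section. The Raychaudhuri equation $\pa_s\operatorname{tr}\chi=-|\chi|^2$ thus gives both bounds on $\theta'$.

The surface $S'$ again has the form $\Lambda X_0+Y'$ with $Y'$ bounded in $\CI$. For its tangent vectors, the Christoffel term in $\bH$ is the vector dual to
\begin{equation}
\label{EqChr}
  r^{-1}q^{AB}\Bigl(\dd w(E_A)\,\pa_w\psi(E_B,\cdot)-\tfrac12\pa_w\psi(E_A,E_B)\,\dd w\Bigr)+\cO(\Lambda^{-3/2}).
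\end{equation}
The displayed term is $\cO(\Lambda^{-2})$. Hence $\bH=-4\Lambda^{-1}\pa_u+\cO(\Lambda^{-3/2})$, and the expansion along the other null normal is negative.
\end{proof}

\section{Collisions}
\label{SC}

For a bounded, simply connected, smooth domain $D\subset\R^2$ containing $y_\pm$, define $G_\pm$ by $-\Delta G_\pm=2\pi\delta_{y_\pm}$ and $G_\pm|_{\pa D}=0$.

\begin{thm}[Main theorem]
\label{ThmMain}
The conclusions of Theorem~\ref{ThmI} hold under assumption \textup{(B)}, and also under the following assumption:
\begin{enumerate}
\item[(A$'$)] $\psi_+,\psi_-$ vanish for $\omega$ near the north pole, and for some domain $D$ as above,
\begin{equation}
\label{EqEG}
  16\mu_+\mu_-|\nabla G_+|\,|\nabla G_-|>1\quad\text{on}\ \pa D.
\end{equation}
\end{enumerate}
In case \textup{(A$'$)}, the trapped sphere has area $\gamma^2(2|D|+o(1))$ as $\gamma\to\infty$.
\end{thm}

Let $D$ be the disc of radius $a$ centered at the midpoint of $y_\pm$, and put $d=\frac12|y_+-y_-|$. The Poisson kernel gives
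\[
  |\nabla G_+||\nabla G_-|\geq\frac{(a^2-d^2)^2}{a^2(a^2+d^2)^2}.
\]
If $d>0$, the choice $a=2d$ shows that \eqref{EqEG} holds when $b<\frac65M$. If $d=0$, every $a<4\sqrt{\mu_+\mu_-}$ is allowed, and the area tends to $8\pi M^2$ at the upper limit. Thus (A) implies (A$'$). Equality in \eqref{EqEG} is the criterion of \cite{EG}, where solutions are found for $b$ up to about $1.6M$. Shrinking such a configuration slightly makes the inequality strict.

\subsection{Superposition}
\label{SsSup}

Choose $w_0$ so that both $\psi_\pm$ are supported in $w>w_0$. In case (A$'$), let $K=\{|\xi|\leq\xi_0\}$ contain both angular supports. In case (B), let $K=\Sph^2$ and take $w_0>0$; then $\cF$ in \eqref{EqF} is the chronological past of the point $t=w_0$, $r=0$. Let $g_\pm$ be given by Proposition~\ref{PropEx}(1), and extend them by $\eta$ to all of $\cF$. They are in fact flat on the set \eqref{EqF} with a slightly larger $w_0$.

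Below, Lemma~\ref{LemmaPush} will be used with constants $R,W$ which do not depend on $\gamma$. Given these, fix $\Omega=\Omega_\varpi$, where $\varpi=W+1$ for $|\xi|\leq R+1$ and $\varpi\leq w_0$ near the north pole. Set
\[
  \cF_\pm=B_\pm\cF,\quad \Omega_\pm=B_\pm\Omega,\quad \cM=(\cF_+\cap\cF_-)\cup(\Omega_+\cap\cF_-)\cup(\Omega_-\cap\cF_+),
\]
\[
  g_1=(B_+)_*g_++(B_-)_*g_--\eta.
\]
On each of the three open sets making up $\cM$, at least one of the two packets is absent. So $g_1$ is Ricci-flat on $\cM$.

\begin{lemma}[Superposition]
\label{LemmaSup}
For large $\gamma$, the following hold.
\begin{enumerate}
\item Fix $c,C>0$. Then $B_\pm$ maps $\{|w|\leq C,\ r\geq1,\ v\leq-cr\}$ into $\cF_\mp$.
\item There is a Ricci-flat metric $g$ with radiation field $(B_+)_*\psi_++(B_-)_*\psi_-$ so that every compact subset of $(\cM,g_1)$ has a neighborhood which embeds isometrically into the maximal future development of $\Sigma$, for large $W$ and then large $T$.
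\end{enumerate}
\end{lemma}
\begin{proof}
We have
\begin{equation}
\label{EqRel}
  B_-^{-1}B_+(u,v,y)=\bigl(\gamma^2v,\ \gamma^{-2}u,\ y+\gamma(y_+-y_-)\bigr).
\end{equation}
In case (A$'$), the numerator of \eqref{EqPlane} at this point is at most $-c\gamma^2r+C'(r+\gamma)$ for $|\xi|\leq\xi_0$. In case (B), this point has $t<0$, and its squared Minkowski distance from the vertex of $\cF$ is
\[
  (r^2-t^2)+w_0(\gamma^2v+\gamma^{-2}u)-w_0^2\leq C'r-cw_0\gamma^2r.
\]
This proves (1).

On $\Omega\setminus\cF$, we have $w\geq w_0$. So $\omega$ stays away from the north pole, and $v=w-r(1-\omega_3)\leq-cr$. By (1), the sets $\cN_\pm=\Omega_\pm\setminus\cF_\pm$ lie in $\cF_\mp$. A past directed causal curve starting in $\cN_\pm$ cannot leave $\Omega_\pm$. It therefore stays in $\cN_\pm$ or enters the flat past set $\cF_+\cap\cF_-$. In either case, $t\to-\infty$ along it if it is inextendible.

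The function $w$ is bounded on $\cN_\pm$, and it does not increase to the past in the flat region. Thus, for large $W$, the set $\cM\cap\{w<W\}$ is a past set. For large $T$, its part in $t\geq-T$ is a globally hyperbolic development of its intersection with $t=-T$. By \cite{CBG}, it remains to find $g$ with $g=g_1$ on this intersection.

In case (A$'$), the metric $g_\pm$ is flat near each point of $\scri^-$ with $\omega\notin K$. The two boosted copies of $K$ are disjoint for large $\gamma$. So $g_1$ is Ricci-flat near all of $\scri^-$, and we take $g=g_1$.

In case (B), the set $\cF_+\cup\cF_-\supset\cM$ meets $\scri^-$ in $\{w<f(\omega)\}$ for a continuous function $f$. Since $w_0$ can be increased slightly, $g_1$ is Ricci-flat near $\scri^-$ for $w<f+3c'$, with some $c'>0$. Apply Proposition~\ref{PropEx}(2) with a smooth $\varpi$ between $f+c'$ and $f+2c'$.
\end{proof}

To prove conclusion (2) of Theorem~\ref{ThmI}, it now suffices to find a trapped sphere in $\cM$.

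\subsection{Proof in case (A$'$)}

Choose $\beta_\pm<8\mu_\pm$ so that
\begin{equation}
\label{EqBeta}
  \beta_+\beta_-|\nabla G_+||\nabla G_-|>4\quad\text{on}\ \pa D.
\end{equation}
We construct the sheet belonging to $\psi_+$ in the frame of that packet, and mostly drop the subscript. The other sheet is constructed in the same way.

\pfstep{Profiles.} There are $c_0>0$ and $\phi\in\CI(\R^2)$ with
\begin{equation}
\label{EqPhi}
  \Delta\phi<2\sigma\ \text{everywhere},\qquad \phi=\beta\log|\xi|-c_0|\xi|^{-1/2}\ \text{for large}\ |\xi|.
\end{equation}
To see this, pick a small closed disc on which $\sigma>0$, with center $\xi_*$. Let $p$ be a smooth function equal to $|\xi-\xi_*|^{-1/2}$ outside this disc; there, $\Delta p>0$. For small $c_0$, the function
\[
  \frac{\beta}{8\pi\mu}\log|\cdot|*\sigma-c_0p
\]
has Laplacian $\frac{\beta}{4\mu}\sigma-c_0\Delta p<2\sigma$. By \eqref{EqSigma}, it has the form required in \eqref{EqPhi} up to an error $\cO(|\xi|^{-1})$. Cutting off this error at a large radius changes the Laplacian by $\cO(|\xi|^{-3})$, which is absorbed by the term $-\frac14c_0|\xi|^{-5/2}$.

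Next, let $R>\xi_0$ be large depending on $\xi_0$ and $D$. Let $\upsilon(\xi)$ be a smooth concave function of $|\xi|$ which equals $-|\xi|^2$ for $|\xi|\leq R$ and is affine for $|\xi|\geq2R$. Then
\begin{equation}
\label{EqSigns}
\begin{gathered}
  \upsilon\leq-R|\xi|\ \text{for}\ |\xi|\geq R,\qquad \Delta\upsilon\leq-c\langle\xi\rangle^{-1},\\
  \Delta\phi\leq-c\langle\xi\rangle^{-5/2}\ \text{where}\ \sigma=0.
\end{gathered}
\end{equation}

\pfstep{The flat sheet.} Let $Z$ be the conformal map from $D$ onto a disc of radius $a$ about $0$, with $Z(y_+)=0$ and $Z'(y_+)=1$. It is a diffeomorphism up to the boundary, and $G=\log(a/|Z|)$. Define $\Lambda\sim\beta\log\gamma$ as the large solution of $\Lambda=\phi(\gamma a/\Lambda)$, where $\phi$ is viewed as a function of $|\xi|$. For $y\in\gamma(\bar D-y_+)$, put
\[
  \xi=\frac\gamma\Lambda Z\Bigl(y_++\frac y\gamma\Bigr),\qquad U=\Lambda\upsilon(\xi)-C_0,\qquad V=\phi(\xi)-\Lambda+\gamma^{-2}U^0_-.
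\]
The constant $C_0>0$ is chosen below. The numbers $U^0_\pm\in[-C\gamma,-R\gamma a_\pm]$ are the constant boundary values of the functions $U$ for the two sheets.

Let $S$ be the graph $u=U$, $v=V$. Its image under $B_+$ has the boundary
\begin{equation}
\label{EqRim}
  u=U^0_+/\gamma,\qquad v=U^0_-/\gamma,\qquad y\in\gamma\,\pa D,
\end{equation}
and so does the other sheet. In the interior, $U>U_+^0$ and $V<\gamma^{-2}U^0_-$. Thus the two sheets meet only along \eqref{EqRim}.

For $|\xi|\leq R$, we have $y=\Lambda\xi+\cO(\Lambda^2/\gamma)$. So $S$ has the form $\Lambda X_0+Y$, with $Y=(-C_0,\phi,0)+o(1)$ in $\CI$. By \eqref{EqPlane}, this part of $S$ lies in $\{w<w_0\}\subset\cF$ if $C_0$ is fixed large enough.

By \eqref{EqPlane} again, a point lies in $\cF$ if $v\leq0$ and $u+2\xi_0|y|\leq-C$. For $|\xi|\geq R$, we have $U\leq-R\Lambda|\xi|$ and $|y|\leq C_D\Lambda|\xi|$, so this part of $S$ lies in $\cF$ too. On all of $S$, we have $u\leq0$ and $\gamma^2v\leq-R\gamma a_-$, while $|y+\gamma(y_+-y_-)|\leq\gamma\operatorname{diam}D$. By \eqref{EqRel}, the criterion applies to $B_-^{-1}B_+S$ as well. Altogether, $B_+S\subset\cF_+\cap\cF_-$.

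\pfstep{Expansions.} Put $\ell=\Lambda\langle\xi\rangle\lesssim\gamma$. The $y$-derivatives of $U$ and $V$ satisfy
\[
  |\nabla U|\lesssim1,\qquad |\nabla^2U|+|\nabla V|\lesssim\ell^{-1},\qquad |\nabla^2V|\lesssim\ell^{-2}.
\]
Hence $q^{AB}=\delta^{AB}+\cO(\ell^{-1})$, and by conformal invariance,
\begin{equation}
\label{EqLap}
\begin{aligned}
  q^{AB}\pa_A\pa_BU&=|Z'|^2\Lambda^{-1}\Delta\upsilon+\cO(\ell^{-2}),\\
  q^{AB}\pa_A\pa_BV&=|Z'|^2\Lambda^{-2}\Delta\phi+\cO(\ell^{-3}).
\end{aligned}
\end{equation}
By \eqref{EqSigns} and Lemma~\ref{LemmaFlat}(1), the surface $S$ is trapped wherever $\sigma=0$, once $\gamma$ is large.

For $|\xi|\leq R$, the null normal $L$ of Lemma~\ref{LemmaPush} has $\dd v(L)=|\dd y(L)|^2=\cO(\Lambda^{-2})$. So \eqref{EqLap} gives
\[
  \theta=\tfrac12\Lambda^{-2}\Delta\phi+\cO(\Lambda^{-3}).
\]
Apply Lemma~\ref{LemmaPush} with $\zeta=1$ near $\operatorname{supp}\sigma$. Where $\zeta=1$, we get
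\[
  \theta'\leq\Lambda^{-2}\bigl(\tfrac12\Delta\phi-\sigma\bigr)+C\Lambda^{-5/2}<0
\]
by \eqref{EqPhi}. Elsewhere, $\theta'\leq\theta<0$. Thus $S'$ is trapped everywhere. The part of it that was moved lies in $\Omega$ and has $v=-\Lambda+\cO(1)$. So $B_+S'\subset\cM$ by Lemma~\ref{LemmaSup}(1), and this part is disjoint from the other sheet.

\pfstep{The corner.} Let $n$ be the inward unit normal of $\pa D$, and put $p_\pm=\beta_\pm|\nabla G_\pm|$. After applying $B_\pm$, the inward conormals along \eqref{EqRim} are
\[
  \nu_+=n-p_+\pa_v+o(1),\qquad \nu_-=n-p_-\pa_u+o(1).
\]
Their sum has squared length $4-p_+p_-+o(1)<0$ by \eqref{EqBeta}, and it is past directed. Lemma~\ref{LemmaCorner} produces a trapped sphere in $\cM$. Each sheet has induced metric $(1+\cO(\Lambda^{-1}))\,\dd y^2$, which gives the stated area. \qed

\subsection{Proof in case (B)}

Fix $w_1\in(0,w_0)$. Let $p$ be the point $t=w_1$, $r=0$, and put $p_\pm=B_\pm p$. The past light cones of $p_+$ and $p_-$ intersect in a hyperboloid in the plane $u=v$. In the frame of either packet, this hyperboloid is the section $p+\lambda_0X_0$, where
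\[
  \lambda_0(\xi)=w_1\frac{\gamma^2-1}{\gamma^2-|\xi|^2},\qquad |\xi|<\gamma.
\]
Note that $\Delta\log\lambda_0>0$.

For each packet, pick a smooth function $f\geq0$ with $\int f=1$ and with compact support in $\{\sigma>0\}$. Let $\xi_1=\gamma/(\log\gamma)^2$. Solve $-\Delta F=2\pi f$ in $|\xi|<\xi_1$ with zero boundary values. Then $F>0$ in the interior, $F=\log\xi_1+\cO(1)$ in $\CI$ on compact sets, and $|\nabla F|=\xi_1^{-1}(1+o(1))$ on the boundary. For a large constant $\Lambda$, put
\[
  \eps=\frac{\log(\Lambda/w_1)}{\log\xi_1},\qquad \lambda=\lambda_0e^{\eps F},\qquad S=\{p+\lambda(\xi)X_0(\xi)\colon|\xi|\leq\xi_1\}.
\]
The two sheets $B_\pm S$ lie in the causal past of the hyperboloid, hence in $\cF_+\cap\cF_-$. They lie on opposite sides of the plane $u=v$ and have the same boundary. By Lemma~\ref{LemmaFlat}(2), they are trapped outside $\operatorname{supp}f$.

As $\gamma\to\infty$ with $\Lambda$ fixed, the sheet $S$ converges on compact sets to $p+\Lambda X_0$. This surface lies in a null plane $v={\rm const}$ and has $\theta=0$. Apply Lemma~\ref{LemmaPush} with $\zeta=1$ near $\operatorname{supp}f$, and with $\mathcal Y$ a bounded set containing the displacements $p+(\lambda-\Lambda)X_0$ for $\gamma\geq\gamma_0(\Lambda)$. The set $\mathcal Y$, and thus the constants of the lemma, can be chosen independently of $\Lambda$. Fix $\Lambda$ so large that $C\Lambda^{-1/2}<\frac12\sigma$ on $\operatorname{supp}f$. For large $\gamma$, we get $\theta'<0$ on $\operatorname{supp}f$, and $\theta'\leq\theta<0$ elsewhere. So $S'$ is trapped, and $B_\pm S'\subset\cM$ by Lemma~\ref{LemmaSup}(1).

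At a point $X$ of the common boundary, let $e$ be its inward unit normal within the hyperboloid. The vectors $\ell_\pm=X-p_\pm$ are past directed null normals of the hyperboloid, and
\[
  -2\eta(\ell_+,\ell_-)=\eta(p_+-p_-,p_+-p_-)=w_1^2(\gamma-\gamma^{-1})^2.
\]
The conormals are $\nu_\pm=e+k_\pm\ell_\pm$, with $k_\pm=\eps|\nabla F_\pm|/\lambda_0>0$. Therefore,
\[
  \eta(\nu_++\nu_-,\nu_++\nu_-)=4-(1+o(1))(\eps\gamma/\xi_1)^2\to-\infty,
\]
since $\eps\gamma/\xi_1$ grows like $\log\gamma$. The sum is past directed, and Lemma~\ref{LemmaCorner} applies. \qed

\subsection{Cauchy data}
\label{SsData}

It remains to prove conclusions (1) and (3) of Theorem~\ref{ThmI}. Fix $\gamma$, and write $g=\eta+r^{-1}H+h$ as in Definition~\ref{DefRad}. Take $W$ so large that $H=0$ for $w\geq W$.

\pfstep{No trapped surfaces initially.} The coordinate spheres in $\Sigma$ are tangent to the cones $w={\rm const}$, and $H$ is trace-free on them. By the calculation \eqref{EqChr}, their outward null expansion is $2r^{-1}(1+o(1))>0$ as $T\to\infty$. At a point of a closed surface in $\Sigma$ where $r$ is maximal, the outward null expansion is at least that of the coordinate sphere. So the surface is not trapped.

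\pfstep{Extension across a thin shell.} Rescale by $\delta=T^{-1}$, so that the slice has coordinates $X\in\R^3$ with $|X|=1+\delta w$. Let $Q$ be the pair consisting of the induced metric minus the Euclidean metric, and the second fundamental form. On $W\leq w\leq W+3$, the $j$-th derivatives of its two components are $\cO(\delta^{3/2-j})$ and $\cO(\delta^{1/2-j})$.

Let $Q'$ be a cutoff of $Q$ to this shell, with $Q'=Q$ for $W+1\leq w\leq W+2$. Let $\Phi$ be the constraint map, and let $f$ be the part of $\Phi(Q')$ supported in $w\geq W+2$. Then
\[
  \|Q'\|_{H^{7/4}\times H^{3/4}}+\|f\|_{H^{-1/4}}=\cO(\delta^{1/4}).
\]

After a linear change of unknowns, the linearization of $\Phi$ at flat data is $\Phi_0(\mathsf h,\pi)=(\pa_i\pa_j\mathsf h^{ij},\pa_i\pi^{ij})$. We use the conic solution operators of \cite{MOT}. For $\varphi\in\CI(\Sph^2)$ with integral $1$, put
\[
  J^i=\varphi\Bigl(\frac X{|X|}\Bigr)\frac{X^i}{|X|^3},\qquad K^{ij}=X^iJ^j.
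\]
Then $\pa_iJ^i=\delta_0$ and $\pa_iK^{ij}=J^j$. So
\[
  \mathsf h^{ij}=K^{ij}*f^0,\qquad \pi^{ij}=J^i*f^j+J^j*f^i-K^{ij}*\pa_kf^k
\]
solves $\Phi_0(\mathsf h,\pi)=(f^0,f^j)$. Use a partition of unity on $1\leq|X|\leq4$, and on each piece take $\varphi$ supported close to the outward direction. This gives a right inverse $\mathsf S$ of $\Phi_0$ on the annulus. It is pseudodifferential of orders $(-2,-1)$, and it preserves the property of being supported in $|X|\geq\rho$ for each $\rho\geq1$.

Since $\frac74>\frac32$, the Sobolev product rules show that
\[
  Q''\mapsto-\mathsf S\bigl(f+\Phi(Q'+Q'')-\Phi(Q')-\Phi_0Q''\bigr)
\]
is a contraction on a small ball in $H^{7/4}\times H^{3/4}$ over $|X|<5$, within the subspace of pairs supported in $w\geq W+2$. Its fixed point has norm $\cO(\delta^{1/4})$. It is smooth: its difference quotients solve the linearized fixed point equation, which is invertible, and one can iterate this. The pair $Q'+Q''$ solves the constraints for $w\geq W+1$, $|X|\leq4$, and it agrees with $Q$ for $W+1\leq w\leq W+2$. We have thus extended $Q$ to $|X|\leq4$.

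\pfstep{Schwarzschild end.} We use the obstruction-free gluing theorem \cite[Theorem~1.7, Remark~1.9]{MOT}. For $s>\frac32$, it joins smooth vacuum data on $1<|X|<2$ and on $32<|X|<64$ by smooth vacuum data, under the following conditions on the differences of their charges:
\begin{itemize}
\item the energy difference $\Delta E$ is positive and small, and $|\Delta P|\leq\frac12\Delta E$;
\item the differences of the centers of mass and of the angular momenta, as well as the squared $H^s\times H^{s-1}$ distances of both data sets from flat data, are smaller than a small constant times $\Delta E$.
\end{itemize}
Rescale by a factor of $2$, and take the outer data to be Schwarzschild with a fixed small mass. The conditions then hold for small $\delta$.

The resulting data on $\R^3$ contain $\Sigma$, so their development contains a trapped sphere. Penrose's theorem \cite{Penrose} gives future null incompleteness. This completes the proof of Theorems~\ref{ThmMain} and~\ref{ThmI}. \qed

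\begin{rmk}[Weak packets]
\label{RmkSmall}
If $\psi$ is replaced by $\eps\psi$ in Proposition~\ref{PropEx}(1), then the proof gives $g-\eta=\cO(\eps)$ on a domain independent of $\eps\leq1$. On a fixed ball $\Sigma$, the data are then small in every $\mathcal C^k$. The argument of \S\ref{SsData}, with $\delta$ fixed and $s$ large, extends them to small data with a Schwarzschild end. Their development is geodesically complete by \cite{LR}. In this sense, neither of two weak packets collapses by itself.
\end{rmk}

\end{document}
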